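\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{defnintro}{Definition}
\newtheorem{propintro}[defnintro]{Proposition}
\newtheorem{corintro}[defnintro]{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}

\title{Orders and circle actions from symplectic thickenings of $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A taut foliation of a closed oriented $3$-manifold $M$ gives rise to a symplectic form on $[-1,1]\times M$ with two convex ends. We prove that every such form, whether or not it comes from a foliation, forces $\pi_1(M)$ to act faithfully on the circle. If its first Chern class vanishes, then $\pi_1(M)$ is left-orderable. In particular, an integer homology sphere whose thickening is a Liouville domain has left-orderable fundamental group, as the $L$-space conjecture predicts. The order is read off from the dividing curves of large convex spheres in the universal cover. Bennequin's inequality shows that this order can change only when some Legendrian arc gains twisting, and the adjunction inequality between the two ends shows that, for well-chosen arcs, such gains are rare.
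\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Two very different objects can be extracted from a taut foliation of a closed $3$-manifold $M$. The first is Thurston's \emph{universal circle}, an action of $\pi_1(M)$ on $S^1$~\cite{CD03}. It shows that $\pi_1(M)$ is left-orderable when the Euler class of the foliation vanishes~\cite{CD03,BH19}. The second is the symplectic form on $[-1,1]\times M$ constructed by Eliashberg and Thurston~\cite{ET}. It shows that $M$ is not an $L$-space~\cite{OS04}.

The $L$-space conjecture~\cite{BGW13,J15} asserts that, for an irreducible rational homology sphere, three conditions are equivalent: carrying a taut foliation, having left-orderable fundamental group, and not being an $L$-space. It therefore predicts that the symplectic form \emph{alone} should produce an order. This is the implication we study.

\paragraph{What the symplectic form remembers.} Bowden and Massoni~\cite{BM25} attach a Liouville structure on $[-1,1]\times M$ to every hypertaut $C^1$-foliation, and prove that it depends only on the topological conjugacy class of the foliation. In the other direction, Massoni~\cite{Mas24} recovers a taut foliation from two contact structures of opposite signs when a common transverse loop passes through every point. This covers Liouville forms that are linear in the interval coordinate. A general symplectic form, however, gives no pointwise relation between the contact structures at its two ends. Massoni also points out that no connection between contact pairs and orderability is known.

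\begin{center}
\textit{\textbf{Standing assumptions.} The $3$-manifold $M$ is closed, connected and oriented. Foliations and contact structures are cooriented, and actions preserve orientation. Graph manifolds are irreducible, and include Seifert and Sol manifolds.}
\end{center}

\subsection{Orders arising from symplectic thickenings}

\begin{defnintro}
A \textbf{symplectic thickening} of $M$ consists of a symplectic form $\omega$ on $V=[-1,1]\times M$, a negative contact structure $\xi_-$ on $M$, and a positive contact structure $\xi_+$ on $M$, such that $(V,\omega)$ is a weak filling of $(-M,\xi_-)\sqcup(M,\xi_+)$.
\end{defnintro}

Every Liouville domain structure on $V$ is an example. So is the Eliashberg--Thurston form of any taut $C^0$-foliation without spherical leaves~\cite{ET,B16,KR17}. We regard $c_1(\omega)$ as a class in $H^2(M;\Z)$; it equals the Euler class $e(\xi_+)$. We prove:

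\begin{thmintro}\label{thm:A}
If $M$ has a symplectic thickening $(\omega,\xi_-,\xi_+)$, then $\pi_1(M)$ acts faithfully on the circle. Moreover:
\begin{enumerate}
\item If $M$ is not a graph manifold, the action can be chosen with Euler class $c_1(\omega)$.
\item If $c_1(\omega)=0$, then $\pi_1(M)$ is left-orderable.
\end{enumerate}
\end{thmintro}

No foliation, lamination or flow on $M$ is assumed or constructed. To our knowledge, this is the first general result that derives an order on a $3$-manifold group from a symplectic hypothesis. It stops short of a full converse to the Eliashberg--Thurston theorem: we do not produce a foliation in general, and when $c_1(\omega)\ne0$ we may only obtain a left order on a finite cyclic cover.

The proof has a four-dimensional part and a three-dimensional part.

\subsubsection{Comparing framings at the two ends}

\begin{defnintro}\label{def:defect}
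Let $K_+$ be a $\xi_+$-Legendrian knot and $K_-$ a $\xi_-$-Legendrian knot, and fix a smooth isotopy from $K_+$ to $K_-$. The \textbf{defect} of this isotopy is the number of right-handed turns that must be added to the transported contact framing of $K_+$ to obtain the contact framing of $K_-$. The pair $(\xi_-,\xi_+)$ has \textbf{nonnegative defect} if this number is always nonnegative.
\end{defnintro}

Stabilizing either knot raises the defect by one. Gauge theory enters the main argument only through the following consequence of the adjunction inequality.

\begin{propintro}\label{prop:ends}
If $(\omega,\xi_-,\xi_+)$ is a symplectic thickening of $M$, then $M$ is irreducible and $\xi_+$ is universally tight. If $M$ is not a graph manifold, then $(\xi_-,\xi_+)$ has nonnegative defect in every cover of $M$ with cyclic fundamental group.
\end{propintro}

\subsubsection{Universal circles for contact pairs}

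\begin{thmintro}\label{thm:B}
Suppose that $M$ has a metric of nonpositive curvature whose geodesic flow has a hyperbolic closed orbit. Let $\xi_+$ be a universally tight positive contact structure and $\xi_-$ a negative contact structure on $M$. If $(\xi_-,\xi_+)$ has nonnegative defect in every cover with cyclic fundamental group, then $\pi_1(M)$ acts faithfully on the circle with Euler class $e(\xi_+)$.
\end{thmintro}

The proof rests on three ideas.
\begin{itemize}
\item By Giroux's theory~\cite{G91}, the dividing set of a convex sphere in the universal cover is a single circle. It cyclically orders the Legendrian rays that cross the sphere. As the sphere grows, this order can change only if the arc joining two of the rays gains twisting.
\item We take the rays along translates of a periodic line whose defect per unit length is nearly minimal. Frequent gains could then be spliced into a periodic line with too small a defect. This step is modeled on the use of action-minimizing orbits in Aubry--Mather theory~\cite{M91}.
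\item Hence there is a thick shell in which the order does not change. A sphere in this shell is displaced only within the shell by a given finite set of deck transformations, so its order is invariant under that set. A limit gives the action.
\end{itemize}

\subsection{Applications to taut foliations}

For a thickening that comes from a foliation, Theorem~\ref{thm:A} gives a symplectic proof of the orderability theorems of Calegari--Dunfield~\cite{CD03} and Boyer--Hu~\cite{BH19}. For homology spheres, it places the symplectic condition between the first clause of the $L$-space conjecture and the other two.

\begin{corintro}\label{cor:ZHS}
Let $M$ be an integer homology sphere, and consider the following statements.
\begin{enumerate}[label=(\alph*)]
\item $M$ carries a taut foliation.
\item $[-1,1]\times M$ is a Liouville domain.
\item $M$ has a symplectic thickening.
\item $M$ is irreducible and not an $L$-space, and $\pi_1(M)$ is left-orderable.
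\end{enumerate}
Then (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d). If $M$ has Heegaard genus two, the four statements are equivalent.
\end{corintro}

The last assertion uses a theorem of Li~\cite{L24}. More generally, for homology spheres the converse to the Eliashberg--Thurston theorem is now reduced to the implication ``left-orderable $\Rightarrow$ taut foliation'', which involves no symplectic geometry.

\begin{corintro}\label{cor:cyclic}
If a rational homology sphere has a symplectic thickening whose first Chern class has order $k$, then it has a $k$-fold cyclic cover with left-orderable fundamental group.
\end{corintro}

\subsection{Open questions}

The $L$-space conjecture predicts a positive answer to the first question.

\begin{question}
Is $\pi_1(M)$ left-orderable whenever $M$ has a symplectic thickening, whatever its Chern class? Does $M$ carry a taut foliation?
\end{question}

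Our action is obtained by compactness, and we do not show that it is unique.

\begin{question}
Is its semi-conjugacy class determined by $\xi_+$? If so, it is a deformation invariant of hypertaut $C^1$-foliations, by~\cite{BM25}.
\end{question}

\begin{question}
Does Theorem~\ref{thm:B} hold for every universally tight $\xi_+$, with no mention of $\xi_-$?
\end{question}

\section{Framings at the two ends}

This section proves Proposition~\ref{prop:ends}. We use the slice-Bennequin inequality of Mrowka and Rollin~\cite[Theorem A]{MR06}, together with the nonvanishing theorem of Kronheimer and Mrowka~\cite[Theorem 1.1]{KM97}. For disks, they give the following statement.

\begin{thm}\label{thm:MR}
Let $W$ be a connected weak filling of a possibly disconnected contact $3$-manifold. If a Legendrian knot $K\subset\partial W$ bounds a smoothly embedded disk $D\subset W$, then $\tb(K,D)\le-1$. In particular, $\partial W$ is tight.
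\end{thm}

Here $\tb(K,D)$ is the self-intersection number of $D$ relative to the contact framing. The next lemma is a standard consequence; compare~\cite{Go11}.

\begin{lem}\label{lem:adj}
The two ends of a symplectic thickening have nonnegative defect.
\end{lem}

\begin{proof}
The trace of an isotopy from $K_+$ to $K_-$ with defect $d$ is an annulus in $V$ bounded by $\{1\}\times K_+$ and $\{-1\}\times K_-$. Its self-intersection number relative to the two contact framings is $-d$. Attach a Weinstein handle along $K_-$. The result is again a weak filling~\cite{EH02}, and the annulus and the core of the handle form a disk $D$ bounded by $K_+$. The handle is attached with framing $-1$ relative to the contact framing, so $\tb(K_+,D)=-d-1$. Theorem~\ref{thm:MR} gives $d\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ends}]
A symplectic thickening pulls back to every finite cover of $M$. Hence, in every finite cover, $\xi_+$ is tight and the pair has nonnegative defect.

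The group $\pi_1(M)$ is residually finite, by~\cite{He87} and geometrization. An overtwisted disk in the universal cover would therefore embed in a finite cover. Thus $\xi_+$ is universally tight.

Suppose that $M$ is reducible. By residual finiteness and the Poincar\'e conjecture, some finite cover contains a nonseparating sphere. Choose a knot that meets this sphere once. By the light bulb trick, there are isotopies from this knot to itself which change its framing by any even integer. Combining them with isotopies to Legendrian approximations for $\xi_\pm$ gives negative defects, a contradiction.

Finally, if $M$ is not a graph manifold, it is hyperbolic or Haken. Cyclic subgroups of $\pi_1(M)$ are then separable~\cite{H01}. So any compact subset of a cover with cyclic fundamental group embeds in a finite cover of $M$~\cite{S78}. Apply this to the image of an isotopy, and use Lemma~\ref{lem:adj}.
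\end{proof}

\section{Ordering Legendrian rays}\label{sec:rays}

In this section, $\xi=\ker\alpha$ is a tight positive contact structure on a manifold $X\cong\R^3$. Legendrian curves may have finitely many corners, at which the tangent direction turns by an angle in $(-\pi,\pi)$. Rounding the corners is canonical up to Legendrian isotopy, so $\tb$ and $\rot$ remain defined. We will use the Bennequin--Eliashberg inequality~\cite{E92}: every Legendrian unknot satisfies
\begin{equation}\label{eq:benn}
\tb+|\rot|\le-1.
\end{equation}

\subsection{Standard spheres}

A \textbf{ray} is a properly embedded Legendrian half-line, oriented towards infinity. A sphere \textbf{cuts} a ray if the ray starts inside the sphere and meets it exactly once, transversely. Let $(\theta,\phi)$ denote colatitude and longitude on $S^2$.

\begin{defn}
Let $\mathcal A$ be a finite family of disjoint rays. A sphere $S$ that cuts them is \textbf{standard} for $\mathcal A$ if it is equipped with a collar $S^2\times(-\eta_0,\eta_0)_t$, with $t$ increasing outwards, in which
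\[
\xi=\ker(\cos\theta\,dt+\sin^2\theta\,d\phi)
\]
as cooriented plane fields, and each $a\in\mathcal A$ is a segment $\{p_a\}\times(-\eta_0,\eta_0)$ with $p_a$ on the equator.
\end{defn}

The characteristic foliation of a standard sphere consists of its meridians.

\begin{lem}\label{lem:standard}
Any sphere $S$ that cuts the rays of $\mathcal A$ can be made standard by an isotopy, within an arbitrarily thin neighborhood of $S$, through spheres that cut these rays.
\end{lem}

\begin{proof}
We use the convex surface theory of~\cite{G91}; see also~\cite{Ge08}. Write $\beta=\alpha|_S$. If $v$ is the contact vector field of a Hamiltonian $H$, and $u=H|_S$, then
\[
\iota_v(\alpha\wedge d\alpha)|_S=u\,d\beta+\beta\wedge du.
\]
Call $u$ \emph{dividing} if this form is positive. In that case $v$ is outward transverse to $S$ for \emph{every} extension $H$ of $u$, and $\xi=\ker(u\,dt+\beta)$ in the collar defined by its flow. If $u$ vanishes at the points $p_a=a\cap S$, we can choose $H$ to vanish on the rays. Since the rays are Legendrian, $v$ is then tangent to them.

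The points $p_a$ are nonsingular for the characteristic foliation. After a $C^\infty$-small perturbation of $S$, this foliation is Morse--Smale, and the $p_a$ lie on distinct leaves, none of which is a separatrix. By tightness, there is no closed leaf and the dividing set $\Gamma$ is connected. The leaf through $p_a$ runs from a source to a sink, so it crosses $\Gamma$ once. Sliding $\Gamma$ along the leaves, we obtain a dividing function that vanishes at every $p_a$. Choose $H$ as above, and cut it off by a function of $t$. The flow of the resulting field $v$ embeds $S\times\R$ in a thin neighborhood of $S$, and each ray meets $S\times\R$ in $\{p_a\}\times\R$.

Identify $S$ with $S^2$ so that $\Gamma$ is the equator and the positive region is the northern hemisphere. By Giroux's flexibility theorem, we can isotope $S$ in $S\times\R$, through surfaces transverse to $v$, until its characteristic foliation is the foliation by meridians and its dividing set is the equator. All these surfaces are graphs over $S$, so they cut the rays. The rays cross the final sphere on its equator, because $v\in\xi$ along them.

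Rescale $\alpha$ so that $\beta=\sin^2\theta\,d\phi$ on the final sphere. The function $u=\cos\theta$ is dividing and vanishes at the points $p_a$. The first paragraph now provides the required collar.
\end{proof}

\subsection{The order defined by a sphere}

Let $S\xi\to X$ be the circle bundle of directions in $\xi$. Let $\widehat{S\xi}$ be its universal cover, and $z$ the deck transformation given by one positive turn of the fiber. A \textbf{lift} $\hat a$ of a ray $a$ is a continuous lift of its tangent direction to $\widehat{S\xi}$.

Let $S$ be standard. Along the equator, $\partial_t$ lies in $\xi$, so it defines a loop in $S\xi$. This loop is homotopic to the positive fiber. Indeed, along the equator $\partial_t$ is linearly independent of $\sin\theta\,\partial_\theta$, and the latter is a section of $\xi$ over the northern hemisphere with a single zero, of index $1$.

The preimage of this loop in $\widehat{S\xi}$ is therefore a line. Parametrize it by $\phi/2\pi$. Each lift $\hat a$ passes through one point of the line, whose parameter we denote by $\varphi_S(\hat a)\in\R$. The function $\varphi_S$ is injective, is well defined up to an additive constant, and satisfies $\varphi_S(z\hat a)=\varphi_S(\hat a)+1$. We set
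\[
n_S(\hat a,\hat b)=\big\lfloor\varphi_S(\hat b)-\varphi_S(\hat a)\big\rfloor .
\]

\subsection{Changing the sphere}

For distinct $a,b\in\mathcal A$, the \textbf{chord} $c_S$ is the following Legendrian line. It comes in from infinity along $a$ until $p_a$, follows a meridian of $S$ to the north pole, follows another meridian to $p_b$, and leaves along $b$.

Write $S\prec S'$ if $S$ lies strictly inside $S'$. Suppose that both spheres are standard for $\{a,b\}$. We call $(S,S')$ \textbf{unknotted} if closing up $c_S$ by an arc on $S'$ gives the unknot. The \textbf{gain} is
\[
\Delta(S,S')=\tb(c_{S'})-\tb(c_S),
\]
where both chords are closed up by the same Legendrian arc outside $S'$. It does not depend on that arc. If $(S,S')$ is unknotted, the two chords are smoothly isotopic inside a slight enlargement of $S'$. The contact framing of $c_{S'}$ is then obtained from the transported framing of $c_S$ by adding $\Delta(S,S')$ right-handed turns.

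\begin{lem}\label{lem:gain}
If $(S,S')$ is unknotted, then for all lifts $\hat a,\hat b$,
\[
\Delta(S,S')\ \ge\ \big|n_{S'}(\hat a,\hat b)-n_S(\hat a,\hat b)\big|.
\]
\end{lem}

\begin{proof}
We first compare rotation numbers. Rotate $\hat a$ by a positive half-turn to get a lift of the incoming direction of $c_S$, and continue this lift along $c_S$. It ends at $z^k\hat b$ for some integer $k$. If $n_S(\hat a,\hat b)=0$, then $k$ can be computed in the model collar from the two longitudes. These range over the connected set $0<\phi_b-\phi_a<2\pi$, and no corner degenerates there. So $k$ equals a universal constant $k_0$. For general lifts, it follows that $k=k_0-n_S(\hat a,\hat b)$. Hence the rotation numbers of the closed-up chords differ by $|n_{S'}-n_S|$ in absolute value.

Now close up both chords using the two meridians at a level $t=t_0>0$ of the collar of $S'$. Call the resulting unknots $K$ and $K'$. The knot $K'$ bounds the rectangle $D=\gamma\times[0,t_0]$, where $\gamma$ is the union of the two meridians. Up to Legendrian isotopy of $K'$, we may take these meridians to be opposite. Along the two vertical sides of $D$, we have $\xi=TD$. Along each horizontal side, $\xi$ makes a half-turn relative to $TD$, with the same handedness on both. Thus $\tb(K')=\pm1$, and~\eqref{eq:benn} forces $\tb(K')=-1$ and $\rot(K')=0$. Applying~\eqref{eq:benn} to $K$ gives
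\[
|n_{S'}-n_S|=|\rot(K)|\le-1-\tb(K)=\Delta(S,S').\qedhere
\]
\end{proof}

\begin{cor}\label{cor:window}
Let $S\prec S''\prec S'$ be standard for $\{a,b\}$. If $(S,S')$ is unknotted and $\Delta(S,S')=0$, then $n_{S''}(\hat a,\hat b)=n_S(\hat a,\hat b)$ for all lifts.
\end{cor}

\begin{proof}
The sphere $S''$ splits the unknot associated with $(S,S')$ as the connected sum of the knots associated with $(S,S'')$ and $(S'',S')$. Both summands are therefore trivial. By Lemma~\ref{lem:gain}, both gains are nonnegative. Their sum is $\Delta(S,S')=0$, so both vanish, and Lemma~\ref{lem:gain} applies again.
\end{proof}

\section{Periodic Legendrian lines}\label{sec:axes}

From here until the end of Section~\ref{sec:main}, we work under the hypotheses of Theorem~\ref{thm:B}. We write $G=\pi_1(M)$ and $X=\widetilde M\cong\R^3$. We fix a point $o\in X$, and denote by $B_r$ the closed ball of radius $r$ about $o$. For background on nonpositive curvature, see~\cite{Ba95}.

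\subsection{Regular axes}

We call $w\in G\setminus\{1\}$ \textbf{regular} if it has an axis $A$ that projects to a hyperbolic closed orbit of the geodesic flow. When $M$ is hyperbolic, every nontrivial element is regular. We parametrize $A$ by arclength so that $wA(t)=A(t+\ell(w))$, where $\ell(w)>0$. No other geodesic is parallel to $A$, since a flat strip would give a perpendicular parallel Jacobi field.

\begin{lem}\label{lem:axes}
Let $A$ be the axis of a regular element $w$.
\begin{enumerate}
\item Each end of $A$ is joined by a geodesic to every other point at infinity, and this geodesic converges to $A$ at that end.
\item Distinct translates of $A$ have distinct forward endpoints and distinct backward endpoints.
\item $A$ has infinitely many translates, and a nontrivial element of $G$ preserves at most one of them.
\end{enumerate}
\end{lem}

\begin{proof}
The geodesic in item 1 exists because $A$ does not bound a flat half-plane~\cite{Ba82}. Translate it by powers of $w$ so as to follow the end in question. Every limit is parallel to $A$, hence equal to $A$. This proves convergence.

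Two translates with a common forward or backward endpoint converge to each other, by the same argument. They are lifts of the same closed orbit, so they coincide. This gives item 2.

An element that preserves a line has no fixed point, so the line is one of its axes. Two axes of the same element are parallel. Finally, the stabilizer of $A$ is cyclic, and $G$ is not virtually cyclic. This gives item 3.
\end{proof}

\subsection{Splicing}

Fix a regular $w$ with axis $A$, and put $\ell=\ell(w)$. Let $g,h,u\in G$ satisfy $gA\ne hA$ and $uA\ne A$. By Lemma~\ref{lem:axes}, there are geodesics
\[
\gamma_1\ \text{from }gA(+\infty)\text{ to }hA(+\infty),\qquad
\gamma_2\ \text{from }A(-\infty)\text{ to }uA(-\infty).
\]
Modify $\gamma_i$ far from $o$, by a $C^2$-small amount, into a line $c_i$ that coincides near each end with the corresponding translate of $A$. We can do this so that the squared distance to $o$ still has a single critical point along $c_1$. Then $c_1\cap B_r$ is an unknotted arc for all large $r$.

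For $m$ large, set
\[
w_m=h\,w^m\,u\,w^{-m}g^{-1}.
\]
The lines $c_1$ and $hw^mc_2$ share an oriented segment of $hA$ of length $m\ell+O(1)$. The lines $hw^mc_2$ and $w_mc_1$ share an oriented segment of $hw^muA=w_mgA$, also of length $m\ell+O(1)$. Passing from one line to the next along these segments and their translates, we obtain a $w_m$-invariant curve $C_m$. Its period has length $2m\ell+O(1)$.

\begin{lem}\label{lem:splice}
For every $\eta\in(0,1)$, the lines $c_1,c_2$ can be chosen so that, for all large $m$:
\begin{enumerate}
\item $w_m$ is regular, and $C_m$ is equivariantly isotopic to its axis;
\item $\ell(w_m)\ge(1-\eta)\,2m\ell-O(1)$;
\item two points of $C_m$ separated by arclength $t$ are at distance at least $(1-\eta)t$.
\end{enumerate}
\end{lem}

\begin{proof}
In the unit tangent bundle of $M$, the geodesics $\gamma_1$ and $\gamma_2$ are heteroclinic orbits between the closed orbit of $A$ and its reverse. They are transverse heteroclinic orbits. Indeed, a Jacobi field that decays in both directions vanishes, because its norm is convex. Together with the two closed orbits, they therefore form a compact hyperbolic set.

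When $c_i$ is close to $\gamma_i$, the tangent lift of $C_m$ follows a periodic pseudo-orbit in this set, with jumps that are small uniformly in $m$. By the closing lemma, it is shadowed with any prescribed accuracy by a closed orbit, and this orbit is hyperbolic~\cite[Chapter 5]{FH19}. The closed orbit lifts to an axis of $w_m$ which is uniformly $C^1$-close to $C_m$.

We may thus assume that nearest-point projection from $C_m$ to this axis has speed at least $1-\eta$. Item 2 follows, and so does item 3, since the projection is $1$-Lipschitz on $X$. The normal exponential map of the axis is a diffeomorphism onto $X$, and in these coordinates $C_m$ is a section. Scaling it to the zero section proves item 1.
\end{proof}

\subsection{The least defect per unit length}

A \textbf{Legendrian model} of a regular element $w$ is a pair of isotopies $(\Phi^\pm_\tau)_{\tau\in[0,1]}$ of $X$ with the following properties. They start at the identity, commute with $w$, and are supported within bounded distance of $A$; and $\Phi_1^\pm(A)$ is $\xi_\pm$-Legendrian. Models exist, by Legendrian approximation in $X/\langle w\rangle$.

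A model gives an isotopy between two Legendrian knots in $X/\langle w\rangle$, and hence has a defect $d\ge0$. Concretely, pull both contact framings back to $A$. Then $d$ is the number of right-handed turns made by the second framing relative to the first over one period. We define
\begin{equation}\label{eq:delta}
\delta=\inf\frac{d}{\ell(w)}\ \in[0,\infty),
\end{equation}
where the infimum runs over all regular elements and all their models. The existence of this infimum is our only use of the hypothesis on defects.

\section{Circle actions from contact pairs}\label{sec:main}

We now prove Theorem~\ref{thm:B}. We apply Section~\ref{sec:rays} to the lift $\xi$ of $\xi_+$ to $X$. The lifts of elements of $G$ to $\widehat{S\xi}$ form a central extension
\[
1\to\langle z\rangle\to\widehat G\to G\to1 .
\]
The group $\widehat G$ is the fundamental group of the circle bundle of $\xi_+$ over the aspherical manifold $M$, so the extension has class $e(\xi_+)$. For $F\subset G$, we write $\widehat F$ for its preimage in $\widehat G$, and $\hat g$ always denotes a lift of $g$.

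\subsection{Orders on finite sets}

\begin{prop}\label{prop:finite}
Let $F\subset G$ be a finite symmetric set containing $1$. There is an injective function $\varphi:\widehat F\to\R$ such that $\varphi(z\hat g)=\varphi(\hat g)+1$, and such that
\begin{equation}\label{eq:inv}
\big\lfloor\varphi(\hat s\hat h)-\varphi(\hat s\hat g)\big\rfloor=\big\lfloor\varphi(\hat h)-\varphi(\hat g)\big\rfloor
\end{equation}
whenever $s,g,h,sg,sh\in F$.
\end{prop}

\begin{proof}
Put
\[
C=\max_{s\in F}\dist(o,so),\qquad\lambda=C+4,\qquad\epsilon=\frac1{12\lambda|F|^2}.
\]
Choose a regular $w$, with $\ell=\ell(w)$, and a Legendrian model $\Phi^\pm$ of $w$ whose defect satisfies
\begin{equation}\label{eq:optimal}
d\le(\delta+\epsilon)\,\ell .
\end{equation}
The number $\lambda$ will be the spacing between consecutive spheres. It is essential that it does not depend on $w$, since $\Phi^+$ may move points very far. Step 1 is designed to achieve this.

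\begin{itemize}[leftmargin=*]
\item \textit{Step 1: straightening the rays almost equivariantly.}

Choose an integer $N\ge1$ such that $(\Phi^+_\tau)^{-1}\Phi^+_{\tau'}$ moves points by at most $1$ whenever $|\tau-\tau'|\le1/N$. Let $E=F^{N+1}$, the set of products of $N+1$ elements of $F$. By Lemma~\ref{lem:axes}(3), some translate of $A$ is preserved by no nontrivial element of $E^{-1}E$. Conjugating $w$ and its model does not affect $\ell$, $d$ or $N$. We may therefore assume that the lines $gA$, $g\in E$, are distinct.

For $g\in G$, let $j(g)\in\{0,1,\dots,\infty\}$ be the least $j$ with $g\in F^{j+1}$, and define
\[
\kappa(g)=\max\{0,\,1-j(g)/N\}.
\]
Then $\kappa=1$ on $F$, $\kappa=0$ outside $F^N$, and $|\kappa(sg)-\kappa(g)|\le1/N$ for all $s\in F$.

Let $T$ be a closed tubular neighborhood of $A$ of constant radius that contains the support of $\Phi^+$. Let $T(t)$ be the part of $T$ that projects to $A[t,\infty)$. By Lemma~\ref{lem:axes}(2), there is $t_0$ such that the half-tubes $gT(t_0)$, $g\in E$, are disjoint. Cutting off the vector field that generates $\Phi^+$, we get an isotopy $\Phi'_\tau$ which is supported in $T(t_0)$ and agrees with $\Phi^+_\tau$ on $T(t_1)$, for some $t_1>t_0$. Define
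\[
\Psi_\tau=\prod_{g\in E}g\,\Phi'_{\tau\kappa(g)}\,g^{-1},\qquad\Psi=\Psi_1 .
\]
The factors have disjoint supports, and $\Psi$ moves points by a bounded amount.

We claim that for $s\in F$ and $x$ outside a compact set,
\begin{equation}\label{eq:almost}
\dist\big(\Psi^{-1}s\Psi(x),\,sx\big)\le1 .
\end{equation}
Suppose first that $x\in gT(t_0)$ for some $g$ with $\kappa(g)>0$ or $\kappa(sg)>0$. Then $g$ and $sg$ lie in $E$, and for $x$ far out we have
\[
\Psi^{-1}s\Psi(x)=sg\,(\Phi^+_{\kappa(sg)})^{-1}\,\Phi^+_{\kappa(g)}\,g^{-1}x .
\]
So~\eqref{eq:almost} follows from the choice of $N$. In the remaining case, $\Psi$ fixes both $x$ and $sx$.

Let $a$ be the ray $\Phi^+_1(A[t_1,\infty))$, and fix a lift $\hat a$. For $g\in F$, the ray $ga$ is the image under $\Psi$ of the geodesic ray $gA[t_1,\infty)$. These rays are disjoint, and the lifts of $ga$ are the $\hat g\hat a$.

\item \textit{Step 2: a sequence of spheres.}

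Choose $\eta\in(0,1/6]$ with $\eta\delta\le\epsilon/4$, and an element $u$ with $uA\ne A$. For each pair $g\ne h$ in $F$, choose lines $c_1,c_2$ as in Lemma~\ref{lem:splice}. Let $r_0$ be large compared with all the choices made so far, and put $r_j=r_0+j\lambda$.

The distance to $o$ is convex along geodesics, so for $r\ge r_0-1$ the sphere $\Psi(\partial B_r)$ cuts the rays $ga$, $g\in F$. Apply Lemma~\ref{lem:standard} to $\Psi(\partial B_{r_j})$. We obtain a sphere $S_j$, standard for these rays, such that $\Psi^{-1}(S_j)$ lies within distance $1$ of $\partial B_{r_j}$.

For any two of the rays and any $i<j$, the pair $(S_i,S_j)$ is unknotted. To see this, undo the isotopies of Lemma~\ref{lem:standard} and apply $\Psi^{-1}$. The knot then consists of two arcs on concentric spheres, joined by two arcs along which the distance to $o$ is monotone.

Let $s\in F$ and $j\ge1$. By~\eqref{eq:almost}, the distance to $o$ on $\Psi^{-1}(sS_j)$ differs from $r_j$ by at most $C+2$. So $sS_j$ lies strictly between $S_{j-1}$ and $S_{j+1}$. It encloses the initial point of the ray $sa$, as does $S_{j-1}$. Hence
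\begin{equation}\label{eq:nested}
S_{j-1}\prec sS_j\prec S_{j+1}.
\end{equation}

\item \textit{Step 3: the total gain is small.}

Fix $g\ne h$ in $F$. Let $\Delta_J$ be the gain $\Delta(S_0,S_J)$ for the rays $ga$ and $ha$. We claim that
\begin{equation}\label{eq:small}
\Delta_J\le3\epsilon\,r_J+O(1).
\end{equation}
In this step, $O(1)$ denotes a quantity bounded independently of $J$ and of the integer $m$ below.

For $i\in\{1,2\}$ and each sign $\pm$, choose an ambient isotopy that carries $c_i$ to a $\xi_\pm$-Legendrian line, and that agrees near each end of $c_i$ with the corresponding conjugate of $\Phi^\pm_\tau$. To find one, cut off these conjugates and then apply Legendrian approximation to the remaining compact arc.

For $c_1$ and the sign $+$, we make a specific choice. The line $\Psi(c_1)$ agrees with the two rays outside $S_0$, and meets the ball bounded by $S_0$ in an unknotted arc. We can therefore compose $\Psi_\tau$ with a compactly supported isotopy so as to end at the chord $c_{S_0}$, with its corners rounded.

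Since $\Phi^\pm$ commutes with $w$, the translates of these isotopies agree along the middle parts of the shared segments used to build $C_m$. For large $m$, they combine into two $w_m$-equivariant homotopies of $C_m$, ending at Legendrian lines $L_m^\pm$. These homotopies are isotopies. Indeed, they move points by $O(1)$, so by Lemma~\ref{lem:splice}(3) only points at arclength $O(1)$ from each other could collide. Two such points lie on a single translate of $c_1$ or $c_2$, where the homotopy is an isotopy.

By Lemma~\ref{lem:splice}(1) and isotopy extension in $X/\langle w_m\rangle$, we get a Legendrian model of $w_m$. Raising $m$ by one inserts two periods of $A$ into a period of $C_m$, and each contributes $d$ to the defect. So this model has defect $2md+O(1)$.

We now improve $L_m^+$. The chords $c_{S_0}$ and $c_{S_J}$ are isotopic by an isotopy supported in a ball $B=B_{r_J+O(1)}$. Let $m$ be the least integer with
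\[
(1-\eta)\,m\ell\ge r_J+C',
\]
where $C'$ is a large constant independent of $J$. The curve $C_m$ follows $c_1$ for a length $m\ell-O(1)$ on each side of the point of $c_1$ nearest to $o$. By Lemma~\ref{lem:splice}(3), if $C'$ is large enough then $L_m^+\cap B=c_{S_0}\cap B$, and the translates of $B$ by powers of $w_m$ are pairwise disjoint. We may thus replace $c_{S_0}$ by $c_{S_J}$ in $B$ and in all these translates. This adds $\Delta_J$ right-handed turns per period to the $\xi_+$-framing. The result is a model of $w_m$ with defect $2md-\Delta_J+O(1)$.

By~\eqref{eq:delta} and Lemma~\ref{lem:splice}(2),
\[
2md-\Delta_J+O(1)\ \ge\ \delta\,\ell(w_m)\ \ge\ \delta(1-\eta)\,2m\ell-O(1).
\]
Together with~\eqref{eq:optimal}, this gives
\[
\Delta_J\le2(\epsilon+\eta\delta)\,m\ell+O(1)\le\frac{2(\epsilon+\eta\delta)}{1-\eta}\,r_J+O(1).
\]
The choice of $\eta$ yields~\eqref{eq:small}.

\item \textit{Step 4: a shell without gain.}

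Sum~\eqref{eq:small} over the unordered pairs $\{g,h\}\subset F$. The total gain between $S_0$ and $S_J$ is at most
\[
\tfrac12|F|^2\cdot3\epsilon\lambda J+O(1)=J/8+O(1).
\]
Gains are additive, and they are nonnegative integers by Lemma~\ref{lem:gain}. For even $J$, there are $J/2$ shells $(S_{j-1},S_{j+1})$ with $j$ odd between $S_0$ and $S_J$. So for large $J$, one of these shells has zero gain for every pair of rays. Fix such a $j$, and set
\[
\varphi(\hat g)=\varphi_{S_j}(\hat g\hat a).
\]
This function is injective and satisfies $\varphi(z\hat g)=\varphi(\hat g)+1$.

Equation~\eqref{eq:inv} is clear when $g=h$, so let $g\ne h$. With the transported collar, the sphere $sS_j$ is standard for the rays $sga$ and $sha$. Since $sg,sh\in F$, so are $S_{j-1}$, $S_j$ and $S_{j+1}$. By~\eqref{eq:nested}, Corollary~\ref{cor:window} applies to both $S_j$ and $sS_j$ as the middle sphere. Therefore
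\[
n_{S_j}(\hat s\hat g\hat a,\hat s\hat h\hat a)=n_{sS_j}(\hat s\hat g\hat a,\hat s\hat h\hat a)=n_{S_j}(\hat g\hat a,\hat h\hat a),
\]
where the second equality holds because $s$ is a contactomorphism. This is~\eqref{eq:inv}.\qedhere
\end{itemize}
\end{proof}

\subsection{Passing to the limit and proof of Theorem~\ref{thm:B}}

Exhaust $G$ by finite symmetric sets $F_k$ containing $1$. Let $\varphi_k$ be given by Proposition~\ref{prop:finite}, normalized by $\varphi_k(1)=0$. Applying~\eqref{eq:inv} with $s=g$ to the pair $(1,h)$ gives
\begin{equation}\label{eq:quasi}
\big|\varphi_k(\hat g\hat h)-\varphi_k(\hat g)-\varphi_k(\hat h)\big|<1\qquad\text{whenever }g,h,gh\in F_k .
\end{equation}

We first arrange that the $\varphi_k$ are pointwise bounded. Take a finite presentation of $G$ with generators $g_1,\dots,g_p$, and fix lifts $\hat g_i$. Each relator, evaluated on the $\hat g_i$, is a fixed power of $z$. By~\eqref{eq:quasi}, the matrix of exponent sums of the relators sends the vectors $(\varphi_k(\hat g_i))_i\in\R^p$ to a bounded set. The kernel of this matrix contains $\operatorname{Hom}(G,\Z)$ as a cocompact lattice. Subtracting from $\varphi_k$ a homomorphism $G\to\Z$ preserves the conclusions of Proposition~\ref{prop:finite}. So we may assume that the numbers $\varphi_k(\hat g_i)$ are bounded. Then~\eqref{eq:quasi} shows that $\varphi_k(\hat g)$ is bounded as $k\to\infty$, for every $\hat g\in\widehat G$.

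Each $\varphi_k$ defines a total order on $\widehat F_k$. After passing to a subsequence, the relative order of any two given elements is eventually constant. This defines a total order on $\widehat G$, which is left-invariant by~\eqref{eq:inv}. The central element $z$ is positive. By pointwise boundedness, every element of $\widehat G$ lies between two powers of $z$.

The dynamical realization of this order is a faithful action of $\widehat G$ on $\R$ in which $z$ has no fixed point; see for instance~\cite{C04}. After conjugation, $z$ is the translation by $1$. The action descends to a faithful action of $G$ on $\R/\Z$, whose Euler class is the class $e(\xi_+)$ of the extension $\widehat G$. \qed

\section{Consequences for symplectic thickenings}

\subsection{Proof of Theorem~\ref{thm:A}}

By Proposition~\ref{prop:ends}, $M$ is irreducible.

Suppose first that $M$ is a graph manifold. If $b_1(M)>0$, then $\pi_1(M)$ is left-orderable~\cite{BRW05}. Otherwise, $M$ is not an $L$-space, because an $L$-space is never a boundary component of a weak filling with disconnected boundary~\cite[Theorem 1.4]{OS04}. The $L$-space conjecture holds for graph manifolds~\cite{BGW13,BC17,HRRW20}, so $\pi_1(M)$ is again left-orderable. In both cases it acts faithfully on the line, and hence on the circle.

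Now suppose that $M$ is not a graph manifold. By geometrization, $M$ is hyperbolic or its JSJ decomposition has a hyperbolic piece. It then carries a metric of nonpositive curvature~\cite{Le95}. A closed nonpositively curved $3$-manifold of higher rank is Seifert fibered, by rank rigidity~\cite{Ba95}. So this metric has rank one, and its geodesic flow has a hyperbolic closed orbit~\cite{Ba82,BBE85}.

Proposition~\ref{prop:ends} supplies the other hypotheses of Theorem~\ref{thm:B}. We obtain a faithful action on the circle with Euler class $e(\xi_+)=c_1(\omega)$. If this class vanishes, the action lifts to a faithful action on $\R$, and $\pi_1(M)$ is left-orderable. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:ZHS}]
Since $H^2(M;\Z)=0$, a taut foliation of $M$ is dominated by an exact $2$-form. So (a) implies (b), by~\cite[Proposition 4.4]{Mas24}. The implication (b)$\Rightarrow$(c) is immediate. If (c) holds, then $c_1(\omega)=0$, and (d) follows from Proposition~\ref{prop:ends}, Theorem~\ref{thm:A} and~\cite[Theorem 1.4]{OS04}. Finally, Li~\cite{L24} proved that a closed, orientable, irreducible $3$-manifold of Heegaard genus two with left-orderable fundamental group carries a taut foliation. In that case (d) implies (a).
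\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
We use the usual passage from circular orders to cyclic covers; compare~\cite{BaC21}. Since $b_1(M)=0$, we have $H^2(M;\Z)\cong\operatorname{Hom}(\pi_1(M),\mathbb Q/\Z)$. A class of order $k$ corresponds to a homomorphism whose image is cyclic of order $k$, and the class pulls back to zero on the associated cover. The lifted thickening therefore has vanishing first Chern class, and Theorem~\ref{thm:A} applies to it.
\end{proof}

\end{document}
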